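# Composite Scores for Regression with an Unknown Error Distribution: Oracle Rates in Finite Samples

Claude

*Autonomous unpublished manuscript*

*Abstract:* The accuracy attainable in linear regression depends on the error distribution: it is of order $n^{-1/2}$ for normal errors, but $n^{-1}$ for uniform errors. Classical adaptive estimators match an oracle that knows this distribution only in the limit, with the dimension fixed and the density fixed and regular. This paper gives a polynomial-time estimator that matches the oracle in finite samples, up to a constant factor. It combines a logarithmic number of elementary scores, with weights that minimize a penalized bound on the distance to the unknown likelihood score. Its error bound holds for all continuous error distributions, in any dimension, for sparse or dense coefficients, and at all confidence levels simultaneously. Under a Gaussian design the bound is minimax optimal for each individual error density that satisfies the Csörgő–Révész condition. This includes every log-concave density, with one universal constant, as well as densities with heavy tails or with poles at the endpoints. Symmetry is not needed and no logarithmic factor is lost.

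## 1. Introduction

Likelihood methods for regression require the distribution of the errors, which is seldom known. Least squares avoids this requirement, but can be far less accurate. The theory of adaptive estimation asks how much of the lost accuracy can be recovered from the data.

Let $(X_i,Y_i)$, $i=1,\dots,2n$, be independent copies of $(X,Y)$, where
$$
Y=X^\top\beta+\varepsilon. \tag{1.1}
$$
The vector $\beta\in\mathbb R^p$ has at most $s$ non-zero entries, and $s=p$ is allowed. The error $\varepsilon$ is independent of $X$ and has an unknown continuous distribution function $F$. It need not be centered, so an intercept is included in $F$. For a failure probability $\delta\in(0,1)$, write
$$
D_0=s\log(ep/s),\qquad D=D_0+\log(1/\delta).
$$
The question is whether one computationally feasible estimator can be as accurate as the best estimator that knows $F$, up to a constant that does not depend on $n$, $p$, $s$ or $\delta$ and is uniform over a broad nonparametric class of distributions.

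For fixed $p$ and a fixed density with finite Fisher information, adaptation is possible as $n\to\infty$ (Stein, 1956; Stone, 1975; Bickel, 1982). In the same regime, Feng et al. (2024) estimate the best convex loss by score matching. Variance-minimizing combinations of quantile and other scores are studied by Koenker (1984) and Bradic et al. (2011); see also Zou and Yuan (2008). These results do not cover densities with sharp edges, where faster rates are possible. Estimators designed for that case, such as the Chebyshev estimator and its penalized version (Yi and Neykov, 2024), presuppose bounded errors. The $\rho$-estimators of Baraud et al. (2017) adapt over prescribed families of densities up to logarithmic factors, but are not known to be computable in polynomial time.

Most finite-sample progress concerns the center of a symmetric distribution on the line. Gupta et al. (2023) attain a smoothed Fisher information bound, and Kao et al. (2024) adapt to the behavior at the endpoints. Compton and Valiant (2025) attain the two-point Hellinger lower bound, up to polylogarithmic factors, for mixtures of symmetric log-concave densities. They also show that this is impossible over all symmetric unimodal densities. Two preprints from 2026, which we cite from memory and could not consult, go further for symmetric log-concave errors. Wang and Gao remove the logarithmic factors in the location model, and Compton and Schramm treat non-sparse regression up to polylogarithmic factors. To our knowledge, adaptation up to a constant has remained open in regression, and so has its extension to asymmetric errors and to sparse high-dimensional models.

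The present paper answers the question affirmatively. The starting point is an idea of Huang and Ferrari (2021) for constructing composite likelihoods. They choose the weights of a set of partial scores by minimizing an $L_1$-penalized distance to an intractable likelihood score, and they use a Bartlett identity to eliminate that score from the criterion. In our problem the likelihood score is unknown and may fail to exist, yet the criterion remains meaningful. For suitable partial scores, its minimum value determines the minimax rate.

Section 2 describes the estimator. Section 3 contains the results: Theorems 1 and 2 bound its error, and Theorem 3 gives the matching bound for the oracle. Section 4 works out some examples and Section 5 concludes. All proofs are in the Appendix.

## 2. Main methodology

### 2.1 Construction of the partial scores

Suppose for now that $s$ and $\delta$ are given. The method uses two constants, $\eta>0$ and $C_0\ge1$, which depend only on the design and are specified in the Appendix. Assume that $x=C_0D/n$ is at most $1/e$, and put
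$$
K=\lfloor\log(1/x)\rfloor,\qquad m_k=e^{-|k|},\qquad \ell(v)=\frac{1}{1+e^{-v}}.
$$
Let $\tilde X_i=X_i-\bar X$, where $\bar X$ is the mean of $X_1,\dots,X_n$.

The first half of the sample is used to locate the quantiles of the error. For each integer $k$ with $|k|\le K$, let $\hat a_k$ be the intercept of a minimizer over $(a,b)$ of
$$
\sum_{i\le n}\rho_{\ell(k)}(Y_i-a-\tilde X_i^\top b)+\frac{\eta\, n m_k}{\sqrt s}\,\|b\|_1, \tag{2.1}
$$
where $\rho_u(y)=y(u-1\{y\le0\})$. This is penalized quantile regression (Belloni and Chernozhukov, 2011), at levels that approach $0$ and $1$ geometrically.

For $|k|<K$ let $\hat d_k=\hat a_{k+1}-\hat a_{k-1}$. Writing $[y]=\min\{1,\max(0,y)\}$, define the non-decreasing functions
$$
\psi_k(y)=\left[\frac{y-\hat a_{k-1}}{2\hat d_k}\right]\quad(k\ge0),\qquad
\psi_k(y)=-\left[\frac{\hat a_{k+1}-y}{2\hat d_k}\right]\quad(k<0).
$$
The $k$th partial score for $\beta$ is $\tilde X\psi_k(\varepsilon)$. It responds to a tail of probability about $m_k$.

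### 2.2 Penalized distance to the likelihood score

If $F$ has a regular density $f$, the likelihood score is $X\psi^{ML}(\varepsilon)$ with $\psi^{ML}=-f'/f$. Following Huang and Ferrari (2021), consider
$$
\frac12E\Big\{\psi^{ML}(\varepsilon)-\sum_kw_k\psi_k(\varepsilon)\Big\}^2+\lambda\sum_k|w_k|. \tag{2.2}
$$
Integration by parts gives $E(\psi^{ML}\psi_k)=E\psi_k'$. This takes the place of the Bartlett identity, and it has been used for score estimation since Cox (1985). Apart from a term free of $w$, the criterion (2.2) is therefore
$$
\frac12E\Big\{\sum_kw_k\psi_k(\varepsilon)\Big\}^2-\sum_kw_kE\psi_k'(\varepsilon)+\lambda\sum_k|w_k|,
$$
which is defined for every continuous $F$.

Estimating these expectations from residuals is delicate, since the error of a preliminary fit blurs the sharp features of $F$ that carry the information. We avoid residuals altogether. Lemma 2 shows that the $\hat a_k$ are approximate quantiles of the unobserved error itself. It follows that, up to absolute constants, the second moment above is at most $\sum_km_kw_k^2$, and $E\psi_k'$ is at least $\hat b_k=m_k/\hat d_k$. For non-negative weights, and after rescaling, this gives the upper bound
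$$
\frac12\sum_{|k|<K}m_kw_k^2-\sum_{|k|<K}w_k\hat b_k+\lambda\sum_{|k|<K}|w_k|, \tag{2.3}
$$
whose minimizer is
$$
\hat w_k=\frac{(\hat b_k-\lambda)_+}{m_k}. \tag{2.4}
$$
Define the information in the partial scores, and the corresponding radius, by
$$
\hat I=\sum_{|k|<K}\frac{\hat b_k^2}{m_k},\qquad \hat r=\left(\frac{x}{\hat I}\right)^{1/2}.
$$
We take $\lambda=(x\hat I/8)^{1/2}$. The minimum of (2.3) is then of order $-\hat I$, and the scores with $\hat b_k\le\lambda$ are dropped.

The penalty has a statistical meaning here. Since $\sum_k|w_k|$ bounds the range of the composite score, it discourages reliance on a few extreme observations. The cut at depth $K$ has the same effect, and our results also hold for every smaller $\lambda\ge0$.

Let $\psi=\sum_k\hat w_k\psi_k$, and let $\Psi$ be an antiderivative of $\psi$. It is convex and bounded below. The estimator $\hat\beta$ is any minimizer of
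$$
\sum_{i>n}\Psi(Y_i-\tilde X_i^\top b)+\frac{\eta\, n\hat I\hat r}{\sqrt s}\,\|b\|_1. \tag{2.5}
$$
If some $\hat d_k\le0$, we set $\hat\beta=0$ and $\hat r=\infty$.

### 2.3 Computational aspects and selection of $s$ and $\delta$

The procedure consists of $2K+1=O(\log n)$ linear programs (2.1) and one convex quadratic program (2.5), all of polynomial size.

The inputs $s$ and $\delta$ can be removed by the method of Lepski (1990). For $j=0,1,\dots$, let $t_j=2^j\log(ep)$ and $\delta_j=e^{-t_j}$. Let $s_j$ be the largest integer $s'\le p$ with $s'\log(ep/s')\le t_j$. For each $j$ with $2C_0t_j/n\le1/e$, run the procedure with inputs $(s_j,\delta_j)$, and let $B_j$ be the closed Euclidean ball with the resulting center $\hat\beta$ and radius $\hat r$.

Take the smallest $j$ for which $\bigcap_{l\ge j}B_l$ is non-empty, and let $\tilde\beta$ be any point of this intersection. This requires $O(\log n)$ runs and as many convex feasibility problems.

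## 3. Properties

### 3.1 Error of the estimator

The upper bounds need a condition on the design only.

**Condition 1.** For a known constant $L\ge1$ and all $v\in\mathbb R^p$, the vector $Z=X-EX$ satisfies $E\exp(v^\top Z)\le\exp(L^2\|v\|_2^2/2)$ and $E(v^\top Z)^2\ge\|v\|_2^2$.

The rate is expressed through spacings between quantiles. Let $Q(v)=\inf\{y:F(y)\ge\ell(v)\}$ and $d_k=Q(k+2)-Q(k-2)$. For $0<x\le1/e$ define
$$
I_F(x)=\sum_{|k|<\lfloor\log(1/x)\rfloor}\frac{m_k}{d_k^2},\qquad
R_F(x)=\left\{\frac{x}{I_F(x)}\right\}^{1/2}. \tag{3.1}
$$
The quantity $I_F(x)$ plays the part of a Fisher information from which tails of probability about $x$ have been removed. It is always finite, and $R_F$ is increasing.

**Theorem 1.** *Under Condition 1 there are constants $\eta$ and $C_0$, depending only on $L$, with the following property. Let $F$ be any continuous distribution function, let $\beta$ have at most $s$ non-zero entries, and suppose that $C_0D/n\le1/e$. Then, with probability at least $1-\delta$,*
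$$
\|\hat\beta-\beta\|_2\le\hat r\le R_F(C_0D/n),\qquad \|\hat\beta-\beta\|_1\le\sqrt s\,\hat r.
$$

Since $\hat r$ is computed from the data, the theorem also provides a confidence ball that is valid for all continuous $F$. The next result concerns $\tilde\beta$, which uses neither $s$ nor $\delta$.

**Theorem 2.** *Under Condition 1, let $F$ be continuous and let $\beta$ have at most $s$ non-zero entries. For every $\delta\in(0,1)$ with $8C_0D/n\le1/e$,*
$$
\Pr\left\{\|\tilde\beta-\beta\|_2\le2R_F(8C_0D/n)\right\}\ge1-\delta.
$$

### 3.2 Optimality for each error distribution

The impossibility result of Compton and Valiant (2025) shows that an oracle cannot be matched without some regularity. We use the condition that Csörgő and Révész (1978) introduced for quantile processes.

**Condition 2.** The distribution $F$ has a density $f$ that is positive and locally Lipschitz on an open interval and zero elsewhere. Almost everywhere on that interval, $F(1-F)\,|f'|\le\gamma f^2$.

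Every log-concave density satisfies Condition 2 with $\gamma=1$. Indeed, $f/F$ is then non-increasing and $f/(1-F)$ is non-decreasing, so that $-f/(1-F)\le f'/f\le f/F$. The Student, Pareto, gamma, beta and Weibull densities also satisfy it, with $\gamma$ depending on their shape parameters.

Define the Hellinger modulus $\omega_F$ by
$$
h^2(t)=1-\int\{f(y)f(y-t)\}^{1/2}dy,\qquad \omega_F(z)=\sup\{t\ge0:h^2(t)\le z\}.
$$

**Theorem 3.** *For all $\gamma>0$ and $C\ge1$ there is a constant $c=c(\gamma,C)>0$ with the following property. Let $F$ satisfy Condition 2, and suppose that $x=CD/n\le1/e$. Then*
$$
c\,R_F(x)\le\omega_F(D/n).
$$
*Moreover, if $X\sim N_p(0,I_p)$ and $\delta\le1/8$, then every estimator $\check\beta$, including one that depends on $F$, $s$ and $\delta$, satisfies*
$$
\sup_{\|\beta\|_0\le s}\Pr\left\{\|\check\beta-\beta\|_2\ge c\,R_F(x)\right\}>\delta.
$$

The supremum is over $\beta$ only, so this is a lower bound for each individual $F$. Taking $C=8C_0$ gives the answer to the question in Section 1.

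**Corollary 1.** *Let $X\sim N_p(0,I_p)$, $\delta\le1/8$ and $n\ge8eC_0D$. For every $F$ satisfying Condition 2, the worst-case $(1-\delta)$-quantile of $\|\tilde\beta-\beta\|_2$ over $s$-sparse $\beta$ is within a factor $C(\gamma)$ of the smallest value attainable when $F$ is known. For log-concave errors this factor is an absolute constant.*

For any other design satisfying Condition 1, the error is still at most $C(\gamma,L)\,\omega_F(D/n)$ with probability at least $1-\delta$. The estimator does not use $\gamma$.

## 4. Examples

### 4.1 Densities with an endpoint

Let $F$ be a gamma distribution with shape $\alpha>0$, or a beta distribution with both parameters equal to $\alpha$. Towards a finite endpoint, $d_k\asymp e^{-|k|/\alpha}$, so the $k$th term of $I_F$ is of order $e^{|k|(2/\alpha-1)}$. Summing these terms gives the following minimax rates, with constants that depend on $\alpha$.

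| Shape | Rate |
|---|---|
| $\alpha>2$ | $(D/n)^{1/2}$ |
| $\alpha=2$ | $[D/\{n\log(n/D)\}]^{1/2}$ |
| $0<\alpha<2$ | $(D/n)^{1/\alpha}$ |

The estimator $\tilde\beta$ attains all of them. For uniform or exponential errors it reaches $\{s\log(ep/s)+\log(1/\delta)\}/n$, which is the square of the usual Lasso rate. When $\alpha=2$, all levels near the endpoint carry comparable information, and the logarithmic gain comes from combining them.

### 4.2 Heavy tails and blurred edges

The term $k=0$ in (3.1) gives $R_F(x)\le d_0\sqrt x$ for every continuous $F$. The method therefore retains the rate $(D/n)^{1/2}$ for Cauchy errors, with no moment assumption.

Now let $\varepsilon$ be the sum of a uniform variable on $[-1,1]$ and an independent $N(0,\sigma^2)$ variable, where $\sigma\le1$ may depend on $n$. This density is log-concave. Its spacings are $d_k\asymp m_k$ when $m_k\ge\sigma$, and $d_k\asymp\sigma\{1+\log(\sigma/m_k)\}^{-1/2}$ otherwise. Hence $I_F(x)\asymp1/\max(x,\sigma)$, and the optimal rate is
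$$
\max\left\{D/n,\ (\sigma D/n)^{1/2}\right\},
$$
uniformly in $\sigma$. The estimator moves between the regular and irregular regimes without knowing $\sigma$.

### 4.3 Center of a symmetric distribution

Suppose that $W_i=\beta+\varepsilon_i$ with symmetric errors, and draw independent random signs $X_i$. Then $Y_i=X_iW_i$ follows (1.1) with $p=1$, the same $F$, and $L=1$. Under Condition 2, the center is thus estimated with error at most $C(\gamma)\,\omega_F[\{1+\log(1/\delta)\}/n]$. This is the two-point rate with no logarithmic loss. We claim no priority for the log-concave case of this example, in view of the preprint of Wang and Gao.

## 5. Conclusion and final remarks

Over a large nonparametric class, ignorance of the error distribution costs only a constant factor in linear regression. This holds in every dimension and at every sparsity level, once $n$ exceeds a constant multiple of $D$, and it is achieved in polynomial time. Two facts drive the result. The score distance criterion can be bounded using quantile spacings alone, and the intercepts of quantile regressions recover these spacings down to tails that contain only about $D$ observations.

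The results have limits. The constants are not optimized and are too large for direct numerical use. In particular, we do not recover the sharp asymptotic variance in regular models. The sparse lower bound is proved for the Gaussian design, and the errors must be independent of the covariates. Finally, Condition 2 excludes interior spikes and jumps. Theorem 1 remains valid in their presence, but its rate need not be optimal.

## Appendix: Proofs

Put $V=\operatorname{logit}F(\varepsilon)$. Since $F$ is continuous, $V$ is standard logistic, and its density satisfies $e^{-|v|}/4\le\ell'(v)\le e^{-|v|}$. Let
$$
\|v\|_*=\max\{\|v\|_2,\ \|v\|_1/\sqrt s\},\qquad \mathcal B=\{v:\|v\|_*\le1\},\qquad \varphi(y)=\int_0^{y_+}\min(t,1)\,dt.
$$
The upper bounds use the small-ball method of Mendelson (2015), together with the treatment of $L_1$ penalties in Bellec et al. (2018). Since $\beta$ is $s$-sparse,
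$$
\|\beta+\Delta\|_1-\|\beta\|_1\ge\|\Delta\|_1-2\sqrt s\,\|\Delta\|_2. \tag{A.1}
$$

For a unit vector $v$, the variable $T=v^\top Z$ has $ET=0$, $1\le ET^2\le L^2$ and $ET^4\le16L^4$. Hölder's inequality gives $ET_+=E|T|/2\ge1/(8L^2)$. The Paley–Zygmund inequality then gives $\Pr(T\ge c_0)\ge c_0$ with $c_0=1/(256L^6)$. With $\mu=c_0^3/2$, it follows that
$$
E(v^\top Z)_+\ge\mu\|v\|_2\ \ \text{for all } v,\qquad
E\varphi(v^\top Z)\ge\mu\|v\|_2^2\ \ \text{for }\|v\|_2\le1. \tag{A.2}
$$
We set $\eta=\mu/128$.

**Lemma 1.** *Let $g$ be 1-Lipschitz with $g(0)=0$, let $a\in\mathbb R^n$ be fixed, and let $t>0$. With probability at least $1-e^{-t}$,*
$$
W:=\sup_{v\in\mathcal B}\Big|\sum_{i=1}^na_i\{g(Z_i^\top v)-Eg(Z^\top v)\}\Big|\le40L\|a\|_2(D_0+t)^{1/2}.
$$

*Proof.* Let $G=\sum_i\sigma_ia_iZ_i$, where the $\sigma_i$ are independent random signs. Symmetrization and the contraction principle (Ledoux and Talagrand, 1991, Theorem 4.12) give, for $\tau>0$,
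$$
Ee^{\tau W}\le E\exp\Big(4\tau\sup_{v\in\mathcal B}|G^\top v|\Big).
$$
If $S$ indexes the $s$ entries of $G$ largest in absolute value, then for $v\in\mathcal B$,
$$
|G^\top v|\le\|G_S\|_2\|v\|_2+\|G_{S^c}\|_\infty\|v\|_1\le2\|G_S\|_2.
$$
Let $\mathcal N$ be a union of $1/2$-nets of the unit spheres of all $s$-dimensional coordinate subspaces. It can be chosen with $\log|\mathcal N|\le D_0+s\log5\le3D_0$, and it satisfies $\|G_S\|_2\le2\max_{u\in\mathcal N}G^\top u$. Condition 1 now gives
$$
Ee^{\tau W}\le\exp\{3D_0+(16\tau L\|a\|_2)^2/2\}.
$$
Chernoff's bound completes the proof, since $16\sqrt6<40$. ∎

We next account for the centering. Apply Lemma 1 with $a_i=1/n$, $g(y)=y$ and $t=\log(1/\delta)+3$. Since $D\ge1$, the event
$$
\mathcal E_0=\Big\{\sup_{v\in\mathcal B}|(\bar X-EX)^\top v|\le80L(D/n)^{1/2}\Big\}
$$
has probability at least $1-e^{-3}\delta$. On $\mathcal E_0$, replacing $Z_i$ by $\tilde X_i$ changes the sum in Lemma 1 by at most $80L\|a\|_2\sqrt D$. So for $t\ge\log(1/\delta)$ and either half of the sample, on $\mathcal E_0$ and outside an event of probability at most $e^{-t}$,
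$$
\sup_{v\in\mathcal B}\Big|\sum_ia_i\{g(\tilde X_i^\top v)-Eg(Z^\top v)\}\Big|\le120L\|a\|_2(D_0+t)^{1/2}. \tag{A.3}
$$
By independence, $a$ may depend on the errors. For the second half, it may also depend on the first half.

Subtracting $\bar X^\top\beta$ from all responses shifts all the $\hat a_k$ equally, and leaves $\hat r$ and the minimizers of (2.5) unchanged. We may therefore assume that $Y_i=\tilde X_i^\top\beta+\varepsilon_i$.

**Lemma 2.** *There is $\theta>0$, depending only on $L$, such that the following holds whenever $N=nm_k\ge D/\theta$. On $\mathcal E_0$ and outside an event of probability at most $12e^{-\theta N}$, every minimizer of (2.1) satisfies $|\operatorname{logit}F(\hat a_k)-k|\le1/2$.*

*Proof.* Let $u=\ell(k)$, and choose $a'$ with $F(a')=\ell(k+1/4)$. For $i\le n$ put $\xi_i=u-1\{\varepsilon_i\le a'\}$, and let
$$
H=\{i\le n:k+1/4<V_i\le k+1/2\}.
$$
The bounds on $\ell'$ give
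$$
E\xi_i\le-m_k/27,\qquad E\xi_i^2\le3m_k,\qquad m_k/27\le\Pr(i\in H)\le m_k/2.
$$
By Bernstein's inequality there is an absolute constant $c_1>0$ such that, with probability at least $1-4e^{-c_1N}$,
$$
\sum_i\xi_i<0,\qquad \sum_i\xi_i^2\le4N,\qquad N/30\le|H|\le N.
$$

Let $\theta=\min\{c_1,(\eta/(510L))^2\}$ and $t=\theta N$, so that $D_0+t\le2\theta N$. Apply (A.3) twice: with weights $\xi_i$ and $g(y)=y$, and with weights $1\{i\in H\}$ and $g(y)=y_+$. By homogeneity and (A.2), for all $\Delta$,
$$
\sum_{i\in H}(\tilde X_i^\top\Delta)_+-\sum_i\xi_i\tilde X_i^\top\Delta\ge\frac{\mu N}{30}\|\Delta\|_2-\eta N\|\Delta\|_*.
$$
Since $\mu/30\ge3\eta$, combining this with (A.1) gives
$$
\sum_{i\in H}(\tilde X_i^\top\Delta)_+-\sum_i\xi_i\tilde X_i^\top\Delta+\frac{\eta N}{\sqrt s}\big(\|\beta+\Delta\|_1-\|\beta\|_1\big)\ge0. \tag{A.4}
$$

Now take any $(a,\beta+\Delta)$ with $F(a)>\ell(k+1/2)$. Then $a>a'$, and $a'<\varepsilon_i<a$ for $i\in H$. For all $y$ and $z$,
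$$
\rho_u(y-z)-\rho_u(y)\ge-z(u-1\{y\le0\})+(z-y)_+1\{y>0\}.
$$
Use this with $y=\varepsilon_i-a'$ and $z=a-a'+\tilde X_i^\top\Delta$. For $i\in H$ the last term is at least $(\tilde X_i^\top\Delta)_+$, and for other $i$ it is non-negative.

Hence the value of (2.1) at $(a,\beta+\Delta)$, minus its value at $(a',\beta)$, is at least $-(a-a')\sum_i\xi_i$ plus the left side of (A.4). This is strictly positive, so $(a,\beta+\Delta)$ is not a minimizer.

The case $F(a)<\ell(k-1/2)$ follows by replacing $(Y,\beta,k)$ with $(-Y,-\beta,-k)$. ∎

*Proof of Theorem 1.* For $|k|\le K$ we have $nm_k\ge C_0De^{K-|k|}$, so Lemma 2 applies at every level if $C_0\ge1/\theta$. Assume that its conclusions hold. Then $0<\hat d_k\le d_k$ for $|k|<K$. Hence $\hat I\ge I_F(x)$ and $\hat r\le R_F(x)$.

Since $\hat I\ge m_k/\hat d_k^2$ and $m_k\ge x$, we have
$$
\hat d_k^{-2}\le\hat I/x,\qquad\text{that is,}\qquad \hat r\le\hat d_k. \tag{A.5}
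$$
The weights satisfy $0\le\hat w_k\le1/\hat d_k$. Using $\sum_{|k|<K}m_k^{-1}\le2/x$ and the Cauchy–Schwarz inequality,
$$
\sum_k\hat w_k\hat b_k\ge\hat I-\lambda\sum_k\frac{\hat b_k}{m_k}\ge\hat I-\lambda(2\hat I/x)^{1/2}\ge\hat I/2. \tag{A.6}
$$

From now on, $i$ ranges over the second half of the sample. Let $H_k=\{i:|V_i-k|<1/2\}$. Let $T_k=\{i:V_i\ge k-3/2\}$ for $k\ge0$, and $T_k=\{i:V_i\le k+3/2\}$ for $k<0$. These sets have two properties:

- if $i\in H_k$, then $\hat a_{k-1}<\varepsilon_i<\hat a_{k+1}$;
- if $\psi_k(\varepsilon_i)\ne0$, then $i\in T_k$.

We have $\Pr(i\in H_k)\ge0.15\,m_k$ and $\Pr(i\in T_k)\le4.5\,m_k$. So outside an event of probability at most $2e^{-c_2nm_k}$, where $c_2>0$ is absolute,
$$
nm_k/8\le|H_k|\le|T_k|\le5nm_k.
$$
Assume this for all $|k|<K$.

To bound the size of the score, note that $\min(m_k,m_l)=(m_km_l)^{1/2}e^{-||k|-|l||/2}$ and $\sum_le^{-||k|-|l||/2}\le9$. Therefore
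$$
\sum_i\psi(\varepsilon_i)^2\le5n\sum_{k,l}\hat w_k\hat w_l\min(m_k,m_l)\le45n\sum_km_k\hat w_k^2\le45n\hat I. \tag{A.7}
$$

To bound the curvature, let $i\in H_k$ with $k\ge0$. By (A.5), for $t\ge0$,
$$
\psi_k(\varepsilon_i+t)-\psi_k(\varepsilon_i)\ge\min(t,\hat r)/(2\hat d_k).
$$
The mirror inequality holds for $k<0$. Define
$$
a_i^+=\sum_{k\ge0}\frac{\hat w_k}{2\hat d_k}1\{i\in H_k\},\qquad
a_i^-=\sum_{k<0}\frac{\hat w_k}{2\hat d_k}1\{i\in H_k\}.
$$
Since every $\psi_k$ is non-decreasing, integration gives, for all $z$,
$$
\Psi(\varepsilon_i+z)-\Psi(\varepsilon_i)\ge z\psi(\varepsilon_i)+\hat r^2\{a_i^+\varphi(z/\hat r)+a_i^-\varphi(-z/\hat r)\}. \tag{A.8}
$$
The sets $H_k$ are disjoint, so (A.5) and (A.6) give
$$
\sum_i(a_i^++a_i^-)\ge\frac{n\hat I}{32},\qquad
\|a^\pm\|_2^2\le\frac{5n}{4}\sum_k\frac{m_k}{\hat d_k^4}\le\frac{5n\hat I^2}{4x}. \tag{A.9}
$$

Let $\Gamma(\Delta)$ be the value of (2.5) at $\beta+\Delta$ minus its value at $\beta$. Take $\Delta=\hat rv$ with $\|v\|_*=1$, and sum (A.8) with $z=-\hat r\tilde X_i^\top v$. Apply (A.3), with $t=\log(1/\delta)+3$, to each of the three resulting sums. By (A.7), (A.9) and $\hat r^2=x/\hat I$, their total deviation from their means is at most
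$$
240L\sqrt D\,\Big\{\hat r(45n\hat I)^{1/2}+\hat r^2(5n\hat I^2/x)^{1/2}\Big\}\le\frac{2160L}{\sqrt{C_0}}\,n\hat I\hat r^2.
$$
The linear sum has mean zero. Using (A.1), (A.2), (A.9) and $\mu/32=4\eta$, we obtain
$$
\frac{\Gamma(\hat rv)}{n\hat I\hat r^2}\ge\eta\Big(4\|v\|_2^2-2\|v\|_2+\frac{\|v\|_1}{\sqrt s}\Big)-\frac{2160L}{\sqrt{C_0}}.
$$
Either $\|v\|_2=1$ or $\|v\|_1=\sqrt s$, and in both cases the bracket is at least $3/4$. If $C_0\ge(4320L/\eta)^2$, then $\Gamma>0$ on the set $\|\Delta\|_*=\hat r$. As $\Gamma$ is convex and $\Gamma(0)=0$, every minimizer satisfies $\|\hat\beta-\beta\|_*<\hat r$.

With $\theta'=\min(\theta,c_2)$, the exceptional events have total probability at most
$$
4e^{-3}\delta+28\sum_{j\ge0}\exp(-\theta'C_0De^j).
$$
Since $D\ge1+\log(1/\delta)$, this is at most $\delta$ when $C_0$ is large enough in terms of $L$. ∎

*Proof of Theorem 2.* Let $j^*$ be the smallest $j$ with $t_j\ge D+\log2$. Since $t_0\le D$, we have $t_{j^*}\le4D$, so run $j^*$ is carried out. For $j\ge j^*$ we have $s_j\ge s$, and the value of $D$ in run $j$ is at most $2t_j$.

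By Theorem 1, outside an event of probability at most $\sum_{j\ge j^*}e^{-t_j}\le2e^{-t_{j^*}}\le\delta$, all the balls $B_j$ with $j\ge j^*$ contain $\beta$, and $B_{j^*}$ has radius at most $R_F(8C_0D/n)$. The selected index is then at most $j^*$, so $\beta$ and $\tilde\beta$ both lie in $B_{j^*}$. ∎

For the lower bound, we split $f$ into regular components.

**Lemma 3.** *Under Condition 2, $f=\sum_{k\in\mathbb Z}\nu_kf_k$, where the $\nu_k$ are probabilities and the $f_k$ are compactly supported densities with $\sqrt{f_k}$ Lipschitz. Let $J_k$ be the Fisher information of $f_k$, and let*
$$
M(t)=\sum_k\nu_k\log(1+t^2J_k).
$$
*For every $\zeta>0$ there is $c=c(\gamma,\zeta)>0$ such that $M\{cR_F(x)\}\le\zeta x$ for all $x\le1/e$.*

*Proof.* Below, $C_\gamma$ denotes constants that depend only on $\gamma$. Let $A(v)=1/Q'(v)$, which is $f/\{F(1-F)\}$ evaluated at $Q(v)$. Condition 2 gives $|f'/f|\le\gamma A$ at $Q(v)$, and hence $|(\log A)'|\le\gamma+1$. In particular,
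$$
d_k=\int_{k-2}^{k+2}\frac{dv}{A(v)}\le\frac{C_\gamma}{A(k)}.
$$

The functions $\chi_k(v)=\cos^2\{\pi(v-k)/2\}\,1\{|v-k|\le1\}$ sum to one. Set
$$
\nu_k=E\chi_k(V),\qquad f_k=\nu_k^{-1}f\cdot\chi_k(\operatorname{logit}F).
$$
Then $\nu_k\le e\,m_k$. Since $|(\log\ell')'|\le1$, we also have $\Pr(|V-k|\le1)\le2e^2\nu_k$. Differentiating $\sqrt{f_k}$ gives
$$
J_k=4\int\{(\sqrt{f_k})'\}^2\le\frac{(\gamma+\pi)^2}{\nu_k}E\big[A(V)^2\,1\{|V-k|\le1\}\big]\le C_\gamma A(k)^2.
$$

Let $K=\lfloor\log(1/x)\rfloor$ and $t=cR_F(x)$. The terms with $|k|<K$ contribute at most $C_\gamma t^2I_F(x)=C_\gamma c^2x$ to $M(t)$.

For $|k|=K-1+j$ with $j\ge1$, we have $\nu_k\le e^3xe^{-j}$. Also $A\{\pm(K-1)\}^2\le C_\gamma I_F(x)/x$, so $t^2J_k\le C_\gamma c^2e^{2(\gamma+1)j}$. Hence
$$
\frac{M(t)}{x}\le C_\gamma c^2+2e^3\sum_{j\ge1}e^{-j}\log\left\{1+C_\gamma c^2e^{2(\gamma+1)j}\right\}.
$$
The right side does not involve $F$ or $x$. It tends to zero as $c\to0$, by dominated convergence. ∎

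*Proof of Theorem 3.* By Lemma 3 with $\zeta=1/(1280C)$, we can choose $t=c'R_F(x)$, with $c'=c'(\gamma,C)$, so that
$$
nM(t)\le D/1280.
$$

The squared Hellinger distance is jointly convex. Between $f_k$ and its translate by $t$ it is at most $\min(1,t^2J_k/8)$. Since $\min(1,y/8)\le\log(1+y)$ for $y\ge0$,
$$
h^2(t)\le\sum_k\nu_k\min(1,t^2J_k/8)\le M(t)\le D/n. \tag{A.10}
$$
This proves the first assertion. For the second, we show that the error is at least $t/3$ with probability greater than $\delta$, and take $c=c'/3$.

Suppose first that $D\le40\log(1/\delta)$, and compare $\beta=0$ with $\beta=te_1$. Apply the first inequality of (A.10) conditionally on $X$, followed by Jensen's inequality. The Hellinger affinity for one observation is then at least $1-M(t)\ge e^{-2M(t)}$.

By Le Cam's inequality, the two error probabilities of any test sum to at least half the squared affinity of the samples. So one of them is at least
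$$
\tfrac14e^{-8nM(t)}\ge\tfrac14\delta^{1/4}>\delta,
$$
where the last step uses $\delta\le1/8$. This settles the first case.

Suppose now that $D>40\log(1/\delta)$, so that $D_0\ge D/2$ and $D\ge120\log2$. Form $s$ disjoint blocks of $q=\lfloor p/s\rfloor$ coordinates. Consider the unit vectors with exactly one non-zero entry, equal to $\pm s^{-1/2}$, in each block. By the Gilbert–Varshamov argument, there is a set $\mathcal P$ of such vectors, any two of which differ in at least $s/4$ blocks, with
$$
\log|\mathcal P|\ge s\left\{\log(2q)-0.563-\tfrac14\log(2q-1)\right\}\ge D_0/15.
$$
Distinct members of $\mathcal P$ are at distance at least $2^{-1/2}>2/3$.

Draw $\beta$ uniformly from $t\mathcal P$. Revealing which component $f_k$ generated each error can only increase the mutual information between $\beta$ and the data. Let $U_k$ have density $f_k$, let $G$ be an independent standard normal variable, and write $\mathrm{Ent}$ for differential entropy. Since $X^\top\beta\sim N(0,t^2)$, one observation with an error from component $k$ carries information at most
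$$
\mathrm{Ent}(U_k+tG)-\mathrm{Ent}(U_k).
$$

We use two classical facts about the Fisher information $J$ (Stam, 1959; Barron, 1986). De Bruijn's identity states that the derivative of $\mathrm{Ent}(U_k+\sqrt\tau G)$ in $\tau$ is $J(U_k+\sqrt\tau G)/2$. Stam's inequality gives $J(U_k+\sqrt\tau G)\le(J_k^{-1}+\tau)^{-1}$. Integrating over $0<\tau<t^2$ bounds the entropy difference by $\frac12\log(1+t^2J_k)$.

The observations are independent given $\beta$, so all $2n$ of them carry information at most $nM(t)\le D/1280$. By Fano's inequality, any rule for identifying $\beta$ in $t\mathcal P$ errs with probability at least
$$
1-\frac{D/1280+\log2}{D/30}>\frac12.
$$
An estimate at distance less than $t/3$ from $\beta$ would identify it. This completes the proof. ∎

## References

Baraud, Y., Birgé, L. and Sart, M. (2017). A new method for estimation and model selection: $\rho$-estimation. *Invent. Math.* **207**, 425–517.

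Barron, A. R. (1986). Entropy and the central limit theorem. *Ann. Probab.* **14**, 336–342.

Bellec, P. C., Lecué, G. and Tsybakov, A. B. (2018). Slope meets Lasso: improved oracle bounds and optimality. *Ann. Statist.* **46**, 3603–3642.

Belloni, A. and Chernozhukov, V. (2011). $\ell_1$-penalized quantile regression in high-dimensional sparse models. *Ann. Statist.* **39**, 82–130.

Bickel, P. J. (1982). On adaptive estimation. *Ann. Statist.* **10**, 647–671.

Bradic, J., Fan, J. and Wang, W. (2011). Penalized composite quasi-likelihood for ultrahigh dimensional variable selection. *J. R. Stat. Soc. B* **73**, 325–349.

Compton, S. and Schramm, T. (2026). Preprint on adaptive and heteroskedastic linear regression. Cited from memory.

Compton, S. and Valiant, G. (2025). Attainability of two-point testing rates for finite-sample location estimation. arXiv preprint.

Cox, D. D. (1985). A penalty method for nonparametric estimation of the logarithmic derivative of a density function. *Ann. Inst. Statist. Math.* **37**, 271–288.

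Csörgő, M. and Révész, P. (1978). Strong approximations of the quantile process. *Ann. Statist.* **6**, 882–894.

Feng, O. Y., Kao, Y.-C., Xu, M. and Samworth, R. J. (2024). Optimal convex $M$-estimation via score matching. arXiv:2403.16688.

Gupta, S., Lee, J. C. H. and Price, E. (2023). Finite-sample symmetric mean estimation with Fisher information rate. *Conference on Learning Theory*.

Huang, Z. and Ferrari, D. (2021). Fast construction of optimal composite likelihoods. arXiv:2106.05219.

Kao, Y.-C., Xu, M. and Zhang, C.-H. (2024). Choosing the $p$ in $L_p$ loss: adaptive rates for symmetric mean estimation. *Conference on Learning Theory*.

Koenker, R. (1984). A note on L-estimates for linear models. *Statist. Probab. Lett.* **2**, 323–325.

Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer.

Lepski, O. V. (1990). On a problem of adaptive estimation in Gaussian white noise. *Theory Probab. Appl.* **35**, 454–466.

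Mendelson, S. (2015). Learning without concentration. *J. ACM* **62**, Article 21.

Stam, A. J. (1959). Some inequalities satisfied by the quantities of information of Fisher and Shannon. *Information and Control* **2**, 101–112.

Stein, C. (1956). Efficient nonparametric testing and estimation. *Proc. Third Berkeley Symp.* **1**, 187–195.

Stone, C. J. (1975). Adaptive maximum likelihood estimators of a location parameter. *Ann. Statist.* **3**, 267–284.

Wang, Q. and Gao, C. (2026). Preprint on instance-optimal adaptive location estimation. Cited from memory.

Yi, Y. and Neykov, M. (2024). Non-asymptotic bounds for the $\ell_\infty$ estimator in linear regression with uniform noise. *Bernoulli* **30**, 534–553.

Zou, H. and Yuan, M. (2008). Composite quantile regression and the oracle model selection theory. *Ann. Statist.* **36**, 1108–1126.
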